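\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}

\title{Resonant Delocalization of Interacting Spins\\
and Absence of Many-Body Localization\\ in Long-Range Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Sherrington-Kirkpatrick model is shown to be ergodic at infinite temperature for every non-zero transverse field, at any strength of the random longitudinal field. In the thermodynamic limit the spectral measures of traceless local observables have no atoms. Hence there are no local integrals of motion, and almost all eigenstates are locally thermal. The same holds for the random-field Ising and XXZ models on $\Z^d$ once an arbitrarily weak spin-glass interaction of diverging range is added. It also holds, with no mean-field scaling, for a generic square-summable interaction profile. The proof rests on a criterion of Simon-Wolff type for the conserved quantities of a quantum system in a Gaussian field. The criterion is non-perturbative and is derived by a second-moment analysis of resonances.
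\end{abstract}

\section{Introduction}

Localization in the presence of interactions is commonly studied through Hamiltonians of the form
\be\label{H}
H=\sum_x (h_xZ_x+\Gamma X_x)+\sum_{x\sim y}\big[b\,(X_xX_y+Y_xY_y)+\Delta\, Z_xZ_y\big]+\sum_A J_A\,g_A Z_A
\ee
for $N=n^d$ spins on the torus $(\Z/n\Z)^d$. Here $X_x,Y_x,Z_x$ are the Pauli matrices and $Z_A=\prod_{x\in A}Z_x$. The second sum is over pairs of neighbors, and the third over non-empty sets of at most $p$ sites, with $p\ge2$ fixed. The disorder consists of bounded iid fields $h_x$ and, independently of these, iid standard Gaussian variables $g_A$. The coefficients $J_A\geq0$ are translation invariant. The terms with $\Gamma$ and $b$ are the only ones which move the system between spin configurations. Special cases are the random-field Ising and XXZ models ($J\equiv0$), and the quantum Sherrington-Kirkpatrick (SK) model ($b=\Delta=0$, with pair couplings $J_{\{x,y\}}^2=c/N$).

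A \emph{local observable} is a linear combination of finitely many Pauli strings, fixed independently of $n$. At infinite temperature the state is the normalized trace $\tau_n$. The spectral measure of a local observable $O$ is then defined by
\be\label{mu}
\E\,\tau_n\big(O^*O(t)\big)=\int_\R e^{i\omega t}\,\mu^{(n)}_O(d\omega)\,,\qquad O(t)=e^{iHt}Oe^{-iHt}\,.
\ee
As for one particle, the basic distinction is between the point and the continuous components of this measure, here taken after the limit $n\to\infty$. An atom at $\omega=0$ measures the part of $O$ which never relaxes. For $O=Z_0$ it is the dynamical Edwards-Anderson parameter. The dynamics is called \emph{ergodic} if no traceless local observable has such an atom.

In a many-body localized phase the atom is present, since the spins overlap with quasi-local integrals of motion \cite{BAA,AABS}. For strongly disordered chains such integrals were constructed by Imbrie under an assumption on level spacings \cite{Im}, and the absence of normal conduction is known unconditionally \cite{DGHP}. In the other direction, physical arguments predict that slowly decaying interactions destroy localization at any disorder \cite{Bu06,Yao}. For mean-field spin glasses the question has been examined numerically and by counting resonances \cite{LPS,BLPS,Bu17,MNG}. In particular, Burin \cite{Bu17} argued that the localization threshold of the SK model in random fields vanishes as $N\to\infty$.

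Proofs of delocalization are scarce. Outside of solvable models, the available results concern eigenstates of translation invariant systems \cite{KLW,Mo}, the absence of strictly local conserved quantities \cite{Sh}, or small systems coupled to an external free reservoir which is assumed to supply the required frequencies \cite{JP96,BFS,JP98}. To our knowledge, ergodicity has not been established for any strongly disordered model of the form \eqref{H}, the SK model included.

Our purpose is to prove it, by adapting to interacting spins the resonant delocalization argument of Aizenman and Warzel \cite{AW13,AW}. Theorem~\ref{thm:main} covers the SK model at all $\Gamma\neq0$, and more generally any model \eqref{H} with $(\Gamma,b)\ne(0,0)$ whose pair couplings have a component of diverging range. Theorem~\ref{thm:generic} deduces that on $\Z^d$ ergodicity is generic among square-summable couplings. Neither result restricts the strength of the disorder. The criterion behind both is presented first, in Section~\ref{sec:crit}. The cavity limit through which it is applied is derived in the Appendix.

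\section{A Simon-Wolff criterion for conserved quantities}\label{sec:crit}

\subsection{The one-particle prototype}

Suppose that a rank-one perturbation $H_0+v|\psi\rangle\langle\psi|$, $v\ne0$, has an eigenvector at energy $E$ which is not orthogonal to $\psi$. Then $\int (x-E)^{-2}\mu_0(dx)<\infty$, where $\mu_0$ is the spectral measure of $H_0$ in the state $\psi$ \cite{SW}. This condition fails at $\mu_0$-almost every $E$. In that sense a localized state has to avoid the frequencies of its surroundings.

The method of \cite{AW} turns this into a proof of delocalization through three observations:
\begin{enumerate}
\item localization is insensitive to changes in a small part of the randomness;
\item a homogeneous medium offers resonances at every energy where its density of states is positive;
\item a second-moment bound shows that the resonances have an effect with non-vanishing probability.
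\end{enumerate}
We keep this outline. Rank-one formulae are not available for interacting spins, and Gaussian calculus will take their place.

\subsection{The criterion for a system in a Gaussian field}\label{sec:setup}

Let $\M$ be a von Neumann algebra with separable predual and a faithful normal tracial state $\tau_0$. Let $\alpha^0_t$ be a group of trace-preserving automorphisms, continuous in $L^2(\M)$, and let $B\in\M$ be self-adjoint with $\|B\|\le1$. The field is a real centered stationary Gaussian process with
\[
\E\,\xi(t)\xi(0)=\int e^{i\omega t}\kappa(d\omega)\,,
\]
where $\kappa$ is a finite even measure with a finite second moment. It is realized on its space $\Omega$ of continuous paths, with the shifts $\theta_t$. On $\N=L^\infty(\Omega;\M)$ we use
\[
\tau=\E\,\tau_0\,,\qquad \langle A,A'\rangle=\tau(A^*A')\,,\qquad \|A\|_2^2=\langle A,A\rangle\,,
\]
and $\|\cdot\|$ is the operator norm.

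The coupling $\xi(t)B$ generates the unitary operators
\be\label{W}
W_t=\sum_{k\ge0}i^k\!\!\int_{0<r_1<\dots<r_k<t}\!\!\xi(r_1)\alpha^0_{r_1}(B)\cdots\xi(r_k)\alpha^0_{r_k}(B)\,dr\,,
\ee
with oriented integrals for $t<0$. The dynamics of the driven system is
\be\label{alpha}
\alpha_t(A)(\xi)=W_t\,\alpha^0_t\big(A(\theta_t\xi)\big)\,W_t^*\,.
\ee
This is a group of trace-preserving automorphisms of $\N$, which extends to a continuous unitary group on $L^2(\N)$. We write $B(r)=\alpha_r(B)$, and denote by $\mu_B$ the spectral measure of $B$ for this group.

An \emph{eigenoperator} is an element $Q\in\N$ with $\alpha_t(Q)=e^{iEt}Q$ for some $E\in\R$ and all $t$. For such $Q$ the function $r\mapsto[B(r),Q]$ is stationary in $L^2(\N)$. Thus there is a measure $\nu_Q$, of total mass $\|[B,Q]\|_2^2$, such that
\[
\big\langle [B(r'),Q],[B(r),Q]\big\rangle=\int e^{i\omega(r-r')}\,\nu_Q(d\omega)\,.
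\]
It describes the frequencies at which the field can change $Q$.

\begin{theorem}\label{thm:crit}
For every eigenoperator $Q$,
\be\label{crit}
\nu_Q\le4\|Q\|^2\mu_B\qquad\mbox{and}\qquad \nu_Q\perp\kappa\,.
\ee
In particular, if $\mu_B$ is absolutely continuous with respect to $\kappa$, then all eigenoperators commute with $B$.
\end{theorem}

The coupling is not assumed to be small, and nothing is assumed about the spectral type of $\kappa$. The latter point is essential below, where $\kappa$ is produced by the system itself and is not known explicitly.

The first statement in \eqref{crit} is immediate. For $\phi\in L^1(\R)$,
\[
\int|\hat\phi|^2\,d\nu_Q=\Big\|\Big[\int\phi(r)B(r)\,dr\,,\,Q\Big]\Big\|_2^2\le4\|Q\|^2\int|\hat\phi|^2\,d\mu_B\,.
\]
For the second we shall resample a small part of the field. A fixed $Q$ hardly notices this, whereas resonances would change it by a definite amount.

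\subsection{Weak resampling of the field}

Fix $\eps\in(0,1)$. For $\delta\in(0,1/4)$ set $t=1/\delta$, and divide the frequencies into the bands $I_j=\{\omega: j\delta\le|\omega|<(j+1)\delta\}$, $j\ge0$. A band is called \emph{heavy} if $\kappa(I_j)\ge\delta^{3/2}$. Let $\mathcal G_\delta$ be the union of the heavy bands. For each $L>0$ its complement has $\kappa$-measure at most $(L/\delta+1)\delta^{3/2}+\kappa(\{|\omega|\ge L\})$, and therefore
\be\label{heavy}
\lim_{\delta\downarrow0}\kappa(\R\setminus\mathcal G_\delta)=0\,.
\ee
The resampling rate is chosen to be
\be\label{s}
s(\omega)=\begin{cases}\eps\delta^2/\kappa(I_j)&\mbox{if $\omega\in I_j$ and $I_j$ is heavy,}\\ 0&\mbox{otherwise.}\end{cases}
\ee
It is even, and $s\le\eps\delta^{1/2}\le1/2$. The measure $s\kappa$ gives the same mass $\eps\delta^2$ to all heavy bands. Thus, however irregular $\kappa$ may be, over times up to $t$ the resampled part of the field resembles a white noise. For families $V=(V_\omega)$ of vectors in a Hilbert space we put
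\[
\|V\|_s^2=\int\|V_\omega\|_2^2\,s(\omega)\,\kappa(d\omega)\,.
\]
The following bound is the substitute for the It\^o isometry.

\begin{lemma}\label{lem:iso}
If $V_\omega=\int_0^te^{i\omega r}f(r)\,dr$, with $f$ a bounded measurable Hilbert space valued function, then $\|V\|_s^2\le8\pi\eps\,\sup_r\|f(r)\|_2^2$.
\end{lemma}

\begin{proof}
On any interval $I$ of length $\delta$,
\[
\sup_I\|V_\omega\|_2^2\le\frac2\delta\int_I\|V_\omega\|_2^2\,d\omega+2\delta\int_I\|\partial_\omega V_\omega\|_2^2\,d\omega\,.
\]
Apply this to the two halves of each band, whose $s\kappa$-mass is at most $\eps\delta^2$. Summing and using Plancherel's identity, we get
$\|V\|_s^2\le\eps\delta^2\,(2/\delta+2\delta t^2)\,2\pi\int_0^t\|f(r)\|_2^2\,dr$. Since $t\delta=1$, this is the claim.
\end{proof}

We recall some standard Gaussian calculus \cite[Ch.~1]{Nu}. Each $A\in L^2(\N)$ has a Wiener chaos expansion $A=\sum_k\mathcal I_k(a_k)$. Its kernels $a_k\in L^2(\kappa^{\otimes k};L^2(\M))$ are symmetric, $\|A\|_2^2=\sum_k k!\,\|a_k\|^2$, and $\xi(r)=\mathcal I_1(e^{i\omega r})$. The Malliavin derivative
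\[
\nabla_\omega A=\sum_kk\,\mathcal I_{k-1}\big(a_k(\omega,\cdot)\big)
\]
obeys the Leibniz rule, with $\nabla_\omega\xi(r)=e^{i\omega r}$.

For $\lambda\in[0,1]$ let $\xi^\lambda$ be a copy of $\xi$, jointly Gaussian with it, such that
\[
\E\,\xi^\lambda(r)\xi(0)=\int e^{i\omega r}e^{-\lambda s(\omega)}\kappa(d\omega)\,.
\]
We write $\dd_\lambda A=A(\xi^\lambda)-A(\xi)$, with norms and inner products now averaged over both fields. Then
\be\label{mehler}
\langle A(\xi),A(\xi^\lambda)\rangle=\sum_kk!\int\|a_k\|_2^2\;e^{-\lambda(s(\omega_1)+\dots+s(\omega_k))}\,d\kappa^{\otimes k}\,.
\ee
The next lemma consists of the Poincar\'e inequality and a converse to it, in the spirit of \cite{HK}. The converse plays here the role which the Paley-Zygmund inequality has in \cite{AW}.

\begin{lemma}\label{lem:poin}
For $A$ in the domain of $\nabla$ and $\lambda\in[0,1]$:
\begin{align}
\|\dd_\lambda A\|_2^2&\le2\|\nabla A\|_s^2\,,\label{P1}\\
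\|\nabla A\|_s^2&\le\|\dd_1A\|_2^2+\sup_{\lambda'\in[0,1]}\|\dd_{\lambda'}\nabla A\|_s^2\,.\label{P2}
\end{align}
\end{lemma}

\begin{proof}
Differentiation of \eqref{mehler} in $\lambda$ gives
\[
\tfrac12\|\dd_\lambda A\|_2^2=\int_0^\lambda\!d\lambda'\!\int e^{-\lambda's(\omega)}\,\big\langle\nabla_\omega A(\xi),\nabla_\omega A(\xi^{\lambda'})\big\rangle\,s(\omega)\,\kappa(d\omega)\,.
\]
The inner product equals $\|\nabla_\omega A\|_2^2-\frac12\|\dd_{\lambda'}\nabla_\omega A\|_2^2$, and $\frac12\le e^{-\lambda's}\le1$. Both bounds follow.
\end{proof}

\subsection{The second-moment proof}

Let $Q$ be an eigenoperator with $\|Q\|\le1$. The first-order effect on $Q$ of the resampled field, accumulated over the time $t$, is described by
\be\label{D}
D_\omega=i\int_0^te^{i\omega r}\,[B(r),Q]\,dr\,.
\ee
We estimate $\|D\|_s$ from both sides.

\subsubsection*{The lower bound}

\begin{lemma}\label{lem:low}
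$\|D\|_s^2\ge\frac\eps3\,\nu_Q(\mathcal G_\delta)$.
\end{lemma}

\begin{proof}
By the definition of $\nu_Q$,
\[
\|D\|_s^2=\iint\Big|\int_0^te^{i(\omega+\omega')r}\,dr\Big|^2\,s(\omega)\kappa(d\omega)\,\nu_Q(d\omega')\,.
\]
Let $\omega'$ lie in a heavy band. Since $s\kappa$ is even, the resonant frequencies $\{\omega:|\omega+\omega'|\le\delta\}$ carry $s\kappa$-mass at least $\eps\delta^2/2$. For these $\omega$ the time integral has modulus at least $2t\sin(1/2)>0.9\,t$.
\end{proof}

\subsubsection*{The upper bound}

\begin{lemma}\label{lem:up}
There is a numerical constant $C$ such that $\limsup_{\delta\downarrow0}\|D\|_s\le C\eps$.
\end{lemma}

\begin{proof}
Given $\eta>0$, truncate the chaos expansion of $Q$ to obtain $R$ with $\|Q-R\|_2\le\eta$. This choice does not depend on $\delta$. Since
$\|\nabla R\|_s^2\le\delta^{1/2}\int\|\nabla_\omega R\|_2^2\,\kappa(d\omega)$,
we have $\|\nabla R\|_s\le\eta$ for all small $\delta$. By \eqref{P1}, $Q$ is then insensitive to the resampling:
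\be\label{insens}
\|\dd_\lambda Q\|_2\le4\eta\qquad(0\le\lambda\le1)\,.
\ee
Let $G=e^{-iEt}\alpha_t(R)$. As $Q$ is an eigenoperator, $\|G-Q\|_2\le\eta$ however large $t$ is. Hence
\be\label{dG}
\|\dd_1G\|_2\le6\eta\,.
\ee

The series \eqref{W} and its termwise derivative converge in all $L^q(\Omega)$, $q<\infty$. They yield Duhamel's formula $\nabla_\omega W_r=i\int_0^re^{i\omega r'}B(r')\,dr'\;W_r$. Thus, for any $A$ with a finite chaos expansion,
\be\label{grad}
\nabla_\omega\alpha_r(A)=i\int_0^re^{i\omega r'}\,[B(r'),\alpha_r(A)]\,dr'+e^{i\omega r}\alpha_r(\nabla_\omega A)\,.
\ee
We use this twice. First, with $A=R$ and $r=t$, it shows that
\[
\nabla_\omega G-D_\omega=i\int_0^te^{i\omega r}\,[B(r),G-Q]\,dr+e^{i(\omega-E)t}\alpha_t(\nabla_\omega R)\,.
\]
By Lemma~\ref{lem:iso},
\be\label{GD}
\|\nabla G-D\|_s\le C\eta\,.
\ee
Second, take $A=B$, for which $\nabla B=0$. Lemma~\ref{lem:iso} gives $\|\nabla B(r)\|_s\le C\sqrt\eps$ for $0\le r\le t$. Since $B(r)$ and $Q$ are contractions, \eqref{P1} and \eqref{insens} imply
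\[
\big\|\dd_\lambda[B(r),Q]\big\|_2\le2\|\dd_\lambda B(r)\|_2+2\|\dd_\lambda Q\|_2\le C(\sqrt\eps+\eta)\,.
\]
Another application of Lemma~\ref{lem:iso} gives the second-order estimate
\be\label{dD}
\|\dd_\lambda D\|_s\le C\sqrt\eps\,(\sqrt\eps+\eta)\,.
\ee
Now apply \eqref{P2} to $G$. By \eqref{dG}, \eqref{GD} and \eqref{dD},
\[
\|D\|_s\le\|\nabla G\|_s+C\eta\le\|\dd_1G\|_2+\sup_\lambda\|\dd_\lambda D\|_s+C\eta\le C(\eps+\eta)
\]
for all small $\delta$. Since $\eta$ is arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Let $\nu'$ be the part of $\nu_Q$ which is absolutely continuous with respect to $\kappa$. By \eqref{heavy}, $\nu'(\mathcal G_\delta)\to\nu'(\R)$ as $\delta\downarrow0$. Lemmas~\ref{lem:low} and \ref{lem:up} then give $\eps\,\nu'(\R)\le C\eps^2$ for all $\eps\in(0,1)$. Hence $\nu'=0$. If $\mu_B\ll\kappa$, the two statements in \eqref{crit} are compatible only when $\nu_Q=0$, that is, when $[B,Q]=0$.
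\end{proof}

\section{Resonant delocalization of interacting spins}

We return to the Hamiltonian \eqref{H}. The parameters $\Gamma,b,\Delta$ and the law of $h_x$ are fixed, and $n\to\infty$ along any sequence.

\subsection{Interactions of diverging range}

The assumptions are as follows.
\begin{enumerate}
\item[{\bf A1}] $(\Gamma,b)\neq(0,0)$.
\item[{\bf A2}] $J_A^2=u_A+w_A$, with both terms non-negative and translation invariant. The first does not depend on $n$ and vanishes for sets of diameter larger than some $R_0$. The second may depend on $n$, vanishes for one-point sets, and satisfies
\be\label{A2}
\sum_{A\ni0,\ |A|=k}w_A\to c_k<\infty\quad(2\le k\le p)\,,\qquad \epsilon_n:=\max_{y\ne0}\sum_{A\ni0,y}w_A\to0\,.
\ee
\end{enumerate}

\begin{theorem}\label{thm:main}
Assume {\bf A1} and {\bf A2}.
\begin{enumerate}
\item If $c_2>0$, then for every traceless local observable $O$ all weak limit points of $\mu_O^{(n)}$ are continuous measures.
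\item If $c_k>0$ for some $k$, then no weak limit point of $\mu^{(n)}_{Z_0}$ has an atom at $0$.
\end{enumerate}
\end{theorem}

The measures $\mu_O^{(n)}$ are tight, by Lemma~\ref{lem:mom}. Before giving the proof, let us illustrate the scope of {\bf A2}. The SK model and its mixed $p$-spin extensions correspond to $w_A=c_{|A|}/\binom{N-1}{|A|-1}$. On the lattice one may take power-law couplings,
\[
w_{\{x,y\}}=c_2\,\frac{\dist(x,y)^{-2a}}{\sum_{z\ne0}\dist(0,z)^{-2a}}\,,\qquad 0\le a\le d/2\,,
\]
or Kac couplings whose range diverges with $n$ at an arbitrarily slow rate. In each case $c_2>0$ may be as small as one wishes. The short-range part of $H$ can thus be a strongly disordered Ising or XXZ chain, for which localization is expected at $c_2=0$.

The theorem has the following consequences at finite volume. Let $\overline O_T=T^{-1}\int_0^TO(t)\,dt$.

\begin{corollary}\label{cor}
Let $O$ be as in either part of Theorem~\ref{thm:main}. Then:
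\begin{enumerate}
\item $\E\,\tau_n(|\overline O_T|^2)\to0$ as $n,T\to\infty$, at any relative rate.
\item For any measurably chosen orthonormal eigenbasis $(\psi_j)$ of $H$,
\be\label{ETH}
\lim_{n\to\infty}\E\Big[2^{-N}\sum_j|\langle\psi_j,O\psi_j\rangle|^2\Big]=0\,.
\ee
\item If the random operators $I_n$ commute with $H$ and $\E\,\tau_n(|I_n|^2)\le1$, then $\E\,|\tau_n(I_n^*O)|\to0$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first quantity is the integral of $(\omega T/2)^{-2}\sin^2(\omega T/2)$ against $\mu_O^{(n)}$. Along a subsequence for which $\mu_O^{(n)}\to\mu_O$, its upper limit is at most $\mu_O([-a,a])$ for every $a>0$. It is therefore zero. In the other two statements $O$ may be replaced by $\overline O_T$ without changing the quantity considered. They then follow from the first by the Cauchy-Schwarz inequality.
\end{proof}

Equation \eqref{ETH} is the weak form of the eigenstate thermalization hypothesis. For $c_2>0$ it says that all but a vanishing fraction of the eigenstates are asymptotically maximally mixed on any fixed finite set of spins. The last item excludes local integrals of motion, with no assumption on the decay of their tails.

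\subsection{The system as its own bath}

The long-range couplings act on the spin at $0$ through a field which is asymptotically classical and Gaussian. By homogeneity, the covariance of that field is determined by the autocorrelation of a single spin. This self-consistency is the dynamic mean-field theory formulated for dense spin systems in \cite{Gr}. Its counterpart for classical Langevin dynamics was proved in \cite{BG}. We need it in the following form, which is proved in the Appendix.

\begin{proposition}\label{prop:cav}
Under {\bf A2}, every sequence of sizes has a subsequence along which $\mu^{(n)}_{Z_0}$ converges weakly to a measure $\mu$, and the following holds. There is a system $(\M,\tau_0,\alpha^0)$ as in Section~\ref{sec:setup}, with $\M$ containing the algebra of local observables, such that for the dynamics \eqref{alpha} with
\be\label{self}
B=Z_0\,,\qquad\kappa=\sum_{k=2}^pc_k\,\mu^{*(k-1)}\,,
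\ee
and all local observables $O_i$ and times $t_i$:
\be\label{cav}
\E\,\tau_n\big(O_1(t_1)\cdots O_m(t_m)\big)\to\tau\big(\alpha_{t_1}(O_1)\cdots\alpha_{t_m}(O_m)\big)\,.
\ee
In particular, $\mu_B=\mu$.
\end{proposition}

Thus the bath contains every frequency at which the spin can respond. This is the analog of the positive density of states in the one-particle argument.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a weakly convergent subsequence, pass to a further one as in Proposition~\ref{prop:cav}. We first show that
\be\label{imp}
\mu\ll\kappa\quad\Longrightarrow\quad\mbox{$\mu_O$ is continuous for all traceless local $O$,}
\ee
where $\mu_O=\lim\mu_O^{(n)}$ is the spectral measure of $O$ for $\alpha$. Since $\mu_{O+O'}\le2\mu_O+2\mu_{O'}$, we may take $O\ne1$ to be a Pauli string. Fix $E\in\R$. By the mean ergodic theorem the limit
\[
Q=\lim_{T\to\infty}\frac1T\int_0^Te^{-iEt}\alpha_t(O)\,dt
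\]
exists in $L^2(\N)$. It is an eigenoperator with $\|Q\|\le1$ and
\be\label{atom}
\mu_O(\{E\})=\langle Q,O\rangle\,.
\ee

By Theorem~\ref{thm:crit}, $[Z_0,Q]=0$. This applies equally to all translates of $O$. Now $\|[Z_y,Q]\|_2^2$ is a limit of time averages of the correlation functions in \eqref{cav}, and these are translation invariant. Consequently $Q$ commutes with $Z_y$ for every $y\in\Z^d$.

Being an eigenoperator, $Q$ then commutes with $\alpha_t(Z_y)$ for all $t$. All the random terms of $H$ commute with $Z_y$, so that
\[
K_y:=i[H,Z_y]=2\Gamma\,Y_y+2b\sum_{x\sim y}(Y_yX_x-X_yY_x)
\]
is a non-random local observable. Lemma~\ref{lem:mom} and \eqref{cav} give
$\|\alpha_t(Z_y)-Z_y-tK_y\|_2\le Ct^2$. Hence $Q$ commutes with $K_y$. Conjugation by the operators $Z_x$, $x\sim y$, separates the terms of $K_y$. So $Q$ commutes with $\Gamma Y_y$ and with each $b\,(Y_yX_x-X_yY_x)$.

If $\Gamma\ne0$, it follows that $Q$ commutes with all local observables. If $b\ne0$, it commutes with
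\[
[Z_y,Y_yX_x-X_yY_x]=-2i\,(X_xX_y+Y_xY_y)\,,
\]
and thus with the transposition $\frac12(1+X_xX_y+Y_xY_y+Z_xZ_y)$ of any two neighboring spins. In either case $Q$ commutes with all finite permutations $\pi$ of the spins. Therefore $\langle Q,O\rangle=\langle Q,\pi O\pi^{-1}\rangle$. The operators $\pi O\pi^{-1}$ include infinitely many distinct Pauli strings, and these are orthonormal. Bessel's inequality gives $\langle Q,O\rangle=0$. By \eqref{atom} this proves \eqref{imp}.

If $c_2>0$ then $\kappa\ge c_2\mu$, and the first assertion follows. For the second, suppose that $q=\mu(\{0\})>0$. Then $\kappa\ge c_kq^{k-2}\mu$, so \eqref{imp} applies and yields $q=0$, a contradiction.
\end{proof}

\subsection{Generic square-summable interactions}

The couplings in {\bf A2} vary with the volume. We now consider fixed ones. Let $\mathcal V$ be the set of even summable functions $v:\Z^d\setminus\{0\}\to[0,\infty)$, which is a complete metric space in the $\ell^1$-distance. For $v\in\mathcal V$ and odd $n$, take in \eqref{H} only the pair couplings
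\[
J_{\{x,y\}}^2=v(x-y)\,,
\]
with $x-y$ the shortest representative on the torus. Summability of $v$ means that the field acting on a spin has finite variance.

\begin{theorem}\label{thm:generic}
Assume {\bf A1}. For each $v\in\mathcal V$ and each local observable $O$, the weak limit $\mu_O^v=\lim_n\mu_O^{(n)}$ exists. There is a dense $G_\delta$ set of $v\in\mathcal V$ for which $\mu_O^v$ is continuous for all traceless local $O$. For these $v$ the conclusions of Corollary~\ref{cor} hold.
\end{theorem}

In particular, whatever the disorder, an arbitrarily small change of $v$ produces a model with no many-body localization. The category argument is of the kind used for singular continuous spectrum by Simon \cite{Si}.

\begin{proof}
For $v$ of finite support, each moment of $\mu_O^{(n)}$ is independent of $n$ once $n$ is large. By Lemma~\ref{lem:mom}, on bounded subsets of $\mathcal V$ the moments are Lipschitz in $v$ and the measures have exponential tails, both uniformly in $n$. Hence all moments converge, they determine the limit $\mu_O^v$, and $v\mapsto\mu^v_O$ is weakly continuous.

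The mass of the largest atom is an upper semicontinuous function of a finite measure on $\R$ in the weak topology. Thus for each Pauli string $O\ne1$ and each integer $m\ge1$ the set
\[
\mathcal U_{O,m}=\{v\in\mathcal V:\ \max_E\mu_O^v(\{E\})<1/m\}
\]
is open. By Baire's theorem it remains to show that it is dense.

Let $v^0$ have finite support and let $c>0$. Let $v^R$ be the sum of $v^0$ and the uniform distribution of total mass $c$ on $\{0<|x|_\infty\le R\}$. Choose odd $n_R>2R$ so large that the measure $\mu_O^{(n_R)}$ for the profile $v^R$ lies within $1/R$ of $\mu_O^{v^R}$ in the L\'evy-Prokhorov distance. This sequence of finite systems satisfies {\bf A2} with $u=v^0$ and $c_2=c$. By Theorem~\ref{thm:main}, all limit points of the tight sequence $\mu_O^{v^R}$ are continuous. Upper semicontinuity then gives $v^R\in\mathcal U_{O,m}$ for large $R$. Since $\|v^R-v^0\|_1=c$, the set $\mathcal U_{O,m}$ is dense.

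The proof of Corollary~\ref{cor} used only the absence of an atom at $0$, so it applies here as well.
\end{proof}

\section{Discussion: what the argument leaves open}

\noindent 1.~The results concern infinite temperature, that is, all but a vanishing fraction of the eigenstates. They rule out a fully localized phase. They do not decide whether there are mobility edges at non-zero energy density, as suggested in \cite{BLPS,MNG}. At positive inverse temperature the cavity field is no longer classical, and both Theorem~\ref{thm:crit} and Proposition~\ref{prop:cav} would need quantum versions.

\medskip
\noindent 2.~No rate of relaxation is obtained. Continuity of $\mu_O$ gives the decay of the disorder-averaged correlations \eqref{mu} in the Ces\`aro sense. Whether the limiting measures are absolutely continuous remains open.

\medskip
\noindent 3.~Theorem~\ref{thm:generic} does not cover any specified power law $J_{\{x,y\}}=|x-y|^{-a}$ with $a>d/2$, for a range of which delocalization is predicted \cite{Bu06,Yao}. The spins at distances of order $R$ produce a field of variance $R^{d-2a}$, whose resonant effect should take a time of order $R^{2a-d}$ to develop. One would need this field to remain approximately Gaussian for that long. The Appendix controls only times which stay bounded as the range diverges.

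\appendix

\section*{APPENDIX}

\section{The cavity limit}

Under {\bf A2} we realize each Gaussian term of \eqref{H} as a sum of two independent ones: a \emph{short} term of variance $u_A$ and a \emph{long} term of variance $w_A$. The remaining terms are called \emph{bounded}. Let $H_0$ be obtained from $H$ by deleting the long terms with $0\in A$, and write $O^0(t)=e^{iH_0t}Oe^{-iH_0t}$. Below, $\LL$ stands for either $[H,\,\cdot\,]$ or $[H_0,\,\cdot\,]$, and $\|A\|_q^q=\E\,\tau_n(|A|^q)$.

The first lemma is a version for Gaussian couplings of the familiar factorial bound on nested commutators (cf.~\cite{Par}). It requires only that $\sum_{A\ni0}J_A^2$ be bounded.

\begin{lemma}\label{lem:mom}
Let $O_1,\dots,O_m$ be Pauli strings, the sizes of whose supports add up to $S$, and let $k=k_1+\dots+k_m$. Then
\be\label{mom}
\big|\E\,\tau_n\big((\LL^{k_1}O_1)\cdots(\LL^{k_m}O_m)\big)\big|\le2^S\,C^k\,k!\,.
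\ee
The constant depends only on $d,p,\Gamma,b,\Delta$ and on bounds for $|h_x|$ and $\sum_{A\ni0}J_A^2$. In the setting of Theorem~\ref{thm:generic}, the expectation in \eqref{mom} is Lipschitz in $v$ on bounded subsets of $\mathcal V$, uniformly in $n$.

In particular, there is $a>0$ such that $\sup_n\int e^{a|\omega|}\mu_O^{(n)}(d\omega)<\infty$ for all local $O$.
\end{lemma}

\begin{proof}
Expand each $\LL$ as a sum over the terms of the Hamiltonian, and apply Wick's rule to the Gaussian coefficients. A \emph{diagram} is a sequence of $k$ terms together with a pairing of its Gaussian entries. We read it factor by factor, starting in each factor from the innermost commutator. A diagram contributes only if each term meets a site which is already in use in its factor, either by $O_i$ or by an earlier term. Its \emph{weight} is the product of the variances of its pairs and of the bounds on the coefficients of its bounded terms. Its contribution is at most $2^k$ times its weight.

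At the $j$-th step there are three possibilities:
\begin{enumerate}
\item a bounded term is attached at one of the at most $S+pj$ sites in use;
\item a Gaussian term is attached at one of these sites, and opens a pair;
\item one of the at most $j$ open pairs is closed, which determines the term.
\end{enumerate}
In the first two cases, the weights of the terms which contain a given site add up to at most $C$. The total weight of all diagrams is therefore at most
\[
\prod_{j=1}^kC(S+j)=C^k\,k!\binom{S+k}{k}\le2^S(2C)^k\,k!\,.
\]
This proves \eqref{mom}. The contribution of a diagram depends on $v$ only through the product of its variances. Changing these one at a time, and repeating the count, gives the Lipschitz bound. Finally, $\int\omega^{2k}\mu_O^{(n)}(d\omega)=\|\LL^kO\|_2^2\le C_OC^{2k}(2k)!$, which implies the exponential moment.
\end{proof}

The next lemma states that distant spins evolve independently.

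\begin{lemma}\label{lem:fact}
Assume {\bf A2}. Fix Pauli strings $O_1,\dots,O_m$ and times $t_1,\dots,t_m$. Split the indices into families, and translate the observables of each family $f$ by a vector $y_f$. Then
\be\label{fact}
\E\,\tau_n\Big(\prod_{i}O_i^0(t_i)\Big)-\prod_f\E\,\tau_n\Big(\prod_{i\in f}O^0_i(t_i)\Big)\to0
\ee
as $n\to\infty$ and $\min_{f\ne f'}\dist(y_f,y_{f'})\to\infty$. Here all products of operators are in the order of their indices. Moreover, for fixed $t$, as $n\to\infty$ and $\dist(y,0)\to\infty$,
\be\label{far}
\E\,\tau_n\big(Z_y\,Z_y^0(t)\big)-\E\,\tau_n\big(Z_0\,Z_0(t)\big)\to0\,.
\ee
\end{lemma}

\begin{proof}
We first reduce the claims to polynomials in $\LL$. By the solution of Bernstein's approximation problem \cite{Lu}, for any $t$ and $a,\eta>0$ there is a polynomial $P$ with
\[
|e^{it\omega}-P(\omega)|\le\eta\,e^{a|\omega|/2}\qquad\mbox{for all }\omega\in\R\,.
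\]
Lemma~\ref{lem:mom} then gives $\|e^{it\LL}O_i-P(\LL)O_i\|_2\le C\eta$. This is uniform in $n$ and in the location of $O_i$, and holds for both choices of $\LL$.

Replace the factors in \eqref{fact} by such approximations one after the other, from left to right. At each stage the factors on the right are contractions. The product of those on the left has an $L^2$-norm which, by \eqref{mom}, is bounded in terms of the polynomials already chosen. So the successive values of $\eta$ can be selected to make the total error arbitrarily small, uniformly in $n$ and the $y_f$. It thus suffices to prove \eqref{fact} for factors $\LL^{k_i}O_i$, and likewise for \eqref{far}.

Let $k=\sum k_i$ and $\ell=k\max\{R_0,1\}$. For each long term which opens a pair, select one site in use as its point of attachment. We say that a \emph{collision} occurs if any other site of this term lies within distance $2\ell$ of a site used earlier in the diagram, or of the support of some $O_i$. The number of such sites is bounded independently of $n$. The long terms which contain two given sites have total weight at most $\epsilon_n$. Hence the count in Lemma~\ref{lem:mom} shows that the diagrams with a collision have total weight $O(\epsilon_n)$.

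Consider a diagram without collisions. The \emph{seeds} of a family are the sites in the supports of its observables, and the sites of the long terms opened in its factors other than their points of attachment. Once the $y_f$ are far enough apart, seeds of different families are more than $2\ell$ apart. We claim, by induction on the number $j$ of steps, that each site used by a family is within $j\max\{R_0,1\}$ of one of its seeds. This is clear for steps of the first two kinds. If a family $f$ closes a pair which was opened by $f'$, then the term meets a site used by $f$, while all its sites have been used by $f'$. The induction hypothesis forces $f=f'$, and no new site is added.

It follows that different families use disjoint sets of sites, and that no pair links two families. The trace and the average over the $h_x$ then factorize. The diagrams without collisions are thus in one-to-one correspondence, with equal contributions, with the collision-free terms in the expansion of the product over $f$. The other terms of that expansion have total weight $O(\epsilon_n)$ by the same count. This proves \eqref{fact}.

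For \eqref{far}, translation invariance allows us to replace $Z_0Z_0(t)$ by $Z_yZ_y(t)$. The expansions for $H$ and $H_0$ differ only in diagrams which use the site $0$. Regard $0$ as the support of a further family with no terms. Then all such diagrams have a collision.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cav}]
By Lemma~\ref{lem:mom}, the correlation functions of $H_0$ and $H$ are equicontinuous in the times. A diagonal argument gives a subsequence along which $\mu^{(n)}_{Z_0}\to\mu$ and all the functions
$\E\,\tau_n(O_1^0(t_1)\cdots O^0_m(t_m))$ converge. Their limits define a tracial state on the $*$-algebra generated by the symbols $O^0(t)$. In its GNS representation the generators are bounded, and they generate a von Neumann algebra $\M$ with a faithful normal trace $\tau_0$. The time shifts induce an $L^2$-continuous group $\alpha^0$, and the predual is separable. The symbols $O^0(0)$ satisfy the algebraic relations of the local observables, and we identify them with these. The measure $\mu$ is even and has exponential tails, so $\kappa$ in \eqref{self} is admissible.

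We have
\[
H=H_0+FZ_0\,,\qquad F=\sum_{A\ni0}\sqrt{w_A}\;g'_A\,Z_{A\setminus\{0\}}\,,
\]
with standard Gaussian variables $g'_A$ which are independent of $H_0$. The operator $F$ is diagonal, with Gaussian entries of bounded variance. Hence $\|F\|_q\le C\sqrt q$. Furthermore,
$O(t)=W^{(n)}_tO^0(t)W_t^{(n)*}$, where $W_t^{(n)}=e^{iHt}e^{-iH_0t}$ is given by the series \eqref{W} with $\xi(r)\alpha_r^0(B)$ replaced by $F^0(r)Z_0^0(r)$.

Insert these series in the left side of \eqref{cav}. By H\"older's inequality, the terms with $l$ factors $F$ contribute at most $(C\sqrt l\,)^l/l!$, with $C$ independent of $n$. The same bound applies on the right side of \eqref{cav}. By dominated convergence it thus suffices to find the limit of $\E\,\tau_n(\mathcal W)$, for a word $\mathcal W$ made of $F^0(r_1),\dots,F^0(r_l)$ and of finitely many fixed local observables evolved with $H_0$.

Apply Wick's rule to the $g'_A$. Each pair $(r,r')$ yields a sum over $A\ni0$ with the weight $w_A$, in which $F^0(r)$ and $F^0(r')$ are replaced by $\prod_yZ_y^0(r)$ and $\prod_yZ^0_y(r')$, with $y$ ranging over $A\setminus\{0\}$. Fix $R<\infty$. We may neglect the choices of sets in which two of these sites $y$, or one of them and $0$, are within distance $R$. Indeed, their total weight is $O(R^d\epsilon_n)$. For two sites belonging to different pairs, or for the distance to $0$, this is immediate from \eqref{A2}. For two sites of the same set it follows from translation invariance: for $z\ne0$,
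\[
\sum_{A\ni0}w_A\,\big|\{y\in A:\ y+z\in A\}\big|=\sum_{A\ni0,z}|A|\,w_A\le p\,\epsilon_n\,.
\]

In the remaining terms apply Lemma~\ref{lem:fact}, with one family for each site $y$ and one for the fixed local observables. Letting $n\to\infty$ and then $R\to\infty$, each site $y$ contributes by \eqref{far} the factor $\hat\mu(r-r')=\int e^{i\omega(r-r')}\mu(d\omega)$. Each pair therefore contributes
\[
\sum_{k=2}^pc_k\,\hat\mu(r-r')^{k-1}=\E\,\xi(r)\xi(r')\,.
\]
The limit of $\E\,\tau_n(\mathcal W)$ is thus $\E[\xi(r_1)\cdots\xi(r_l)]$ times the trace $\tau_0$ of the word with the factors $F^0$ removed. This is the corresponding term in the expansion of the right side of \eqref{cav}.
\end{proof}

\end{document}
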